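\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\om}{{\omega}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vt}{{\vartheta}}
\newcommand{\vf}{{\varphi}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\hol}{{\mathbf h}}
\newcommand{\tO}{\widetilde O}
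\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Convergence rates for the random Lorentz gas]{Almost optimal quenched local limit and Berry--Esseen theorems for the random Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We consider a planar Lorentz gas with finite horizon whose scatterers are chosen at random, independently in distant regions, and then frozen. The density is fixed and the disorder need not be small. We prove that for almost every configuration the collision map satisfies a mixing local limit theorem with a deterministic covariance and an error of order $n^{-3/2}$, up to a power of $\ln n$. It will follow that the distribution function and all the moments of the normalized displacement approach the Gaussian ones at the rate $n^{-1/2}$, again up to a power of $\ln n$. The exponent in this Berry--Esseen bound is optimal. The proofs rely on a Poincar\'e type inequality which holds on every table of bounded geometry, and on an estimate of the effect of changing one scatterer.
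\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Quenched limit theorems for chaotic maps driven by a random environment are by now known in a rather precise form. The central limit theorem (CLT) goes back to Kifer \cite{Kif}, and Berry--Esseen and local limit theorems can be found in \cite{HK} and \cite{DFGV}. Hafouta \cite{Haf} obtained asymptotic moments and Edgeworth expansions. He also showed that in a well mixing environment the moments and the distribution function approach their deterministic limits at the rate $n^{-1/2}\ln n$. Arbitrary sequences of expanding maps are treated in \cite{DH1} and \cite{DH2}. In all these works the environment evolves independently of the orbit, so that the characteristic function is given by one product of transfer operators.

This structure is absent from the basic physical example of chaotic motion in a random medium, the Lorentz gas. There a particle moves among fixed convex scatterers, decides by its own motion which part of the environment it meets, and returns many times to the same places. For periodic configurations with finite horizon, the CLT is due to Bunimovich and Sinai \cite{BS}, the local limit theorem to Sz\'asz and Varj\'u \cite{SV}, and expansions were obtained by Fernando and P\`ene \cite{FP}. Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} proved diffusion for periodic tables modified in a bounded region, which is the only nonperiodic case recorded in the recent survey \cite[Section 5.6.3]{DL2}. Hyperbolicity and local ergodicity of aperiodic tables were established by Lenci \cite{Len}. Models in which the particle has time to lose memory between changes of the environment are studied in \cite{AL} and \cite{DL1}, and Lutsko and T\'oth \cite{LT} treat random scatterers in a low density limit.

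In this paper we obtain the rates of \cite{Haf}, up to the power of the logarithm, for the random Lorentz gas itself. Let $T$ be the collision map, $\mu$ its infinite invariant measure, and $h,f$ Lipschitz functions supported on two scatterers, located at $z$ and $z'$. We show that for almost every configuration
\[
\int h\cdot f\circ T^n\,d\mu=\varrho^{-1}\mu(h)\mu(f)\,g_{n\Sigma}(z'-z)+O\big(n^{-\frac32}(\ln n)^C\big),
\]
where $g_{n\Sigma}$ is the centered Gaussian density with covariance $n\Sigma$, and $\Sigma,\varrho$ are deterministic. We are not aware of an earlier convergence rate of any order for a Lorentz gas with disorder throughout the plane and fixed density.

The proof has three parts. First, after conditioning on unstable manifolds the dynamics dissipates the $L^2$ norm, and we show that the amount dissipated near a scatterer controls the oscillation there. This rests on the theory of standard pairs of Chernov and Dolgopyat, as presented in \cite{CM}, and on a uniform version of Sinai's local ergodic theorem, which we prove using sets of finite perimeter. Time reversal plays the role of the centering condition for nonreversible random walks (cf. \cite{Mat}), and the arguments of Nash \cite{Nash}, Davies \cite{Dav} and Widman \cite{Wid} become available. Second, we compare two tables which differ near one point. Although their invariant manifolds are different, we bound the change of the transition probabilities by products of two gradients. Third, we insert this bound into a martingale inequality.

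The last strategy comes from quantitative homogenization of elliptic equations, where it was introduced by Naddaf and Spencer and brought to optimal rates by Gloria and Otto \cite{GO}; see also \cite{GNO}, \cite{AKM}, and \cite{Mou} for rates in the CLT for random conductances. The use of hole filling to close such an estimate (see e.g. \cite{BO}) and the smoothness of the averaged kernel \cite{DD} are also ideas from that field. We use no correctors: the Gaussian law is identified from an approximate semigroup property of the averaged kernel.

The results are stated in Section \ref{sec2}. Sections \ref{sec3}--\ref{sec5} contain estimates for deterministic tables. The two main theorems are proved in Sections \ref{sec6} and \ref{sec7}, and Section \ref{sec8} gives examples.

\section{Preliminaries and main results}\label{sec2}

Fix $\kappa\in(0,1)$. A \emph{table} is a countable family $Q=\{B_i\}$ of compact convex subsets of $\bbR^2$, the scatterers, with the following properties. Their boundaries are $C^3$, the curvature lies in $[\kappa,1/\kappa]$ and its derivative is bounded by $1/\kappa$. Distinct scatterers are at distance at least $\kappa$, and every segment of length $1/\kappa$ meets a scatterer.

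Let $z_i$ be the barycenter of $B_i$. The collision space $\cM$ is the union of the cylinders $\cM_i=\partial B_i\times[-\frac\pi2,\frac\pi2]$, with coordinates $(r,\vf)$: arclength, and the angle between the outgoing velocity and the normal. The collision map $T$ preserves $d\mu=\cos\vf\,dr\,d\vf$. Put $\mu_i=\mu(\cM_i)$, define $X_n$ by $T^nx\in\cM_{X_n(x)}$, and let
\[
S_n=z_{X_n}-z_{X_0}.
\]
This is the displacement after $n$ collisions, up to a bounded error.

\begin{assumption}\label{Ass}
Under $P$, the coordinates of $\om=(\om_v)_{v\in\bbZ^2}$ are independent and identically distributed. The table $Q_\om$ depends measurably on $\om$, and $Q_{\theta_v\om}=Q_\om-v$, where $\theta_v$ is the shift. There is a constant $R$ such that the scatterers with barycenter in $[0,1)^2$ depend only on $\om_v$, $|v|\le R$.
\end{assumption}

We write $\bbE$ for the expectation with respect to $P$ and omit $\om$ from the notation. For $y\in\bbZ^2$ set
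\[
\pi(y)=\sum_{i:\,z_i\in y+[0,1)^2}\mu_i,\qquad \varrho=\bbE\pi(0).
\]
A function on $\cM_i$ is extended by zero to $\cM$, and $\|\cdot\|_{\rm Lip}$ denotes the sum of its supremum norm and its Lipschitz constant on $\cM_i$. Our main result is the following local limit theorem.

\begin{theorem}\label{LLT}
Under Assumption \ref{Ass} there exist a deterministic positive definite matrix $\Sigma$, a constant $C$, and a random variable $n_0$ with finite moments of all orders, such that $P$-a.s. the following holds. For all $n\geq n_0$, all scatterers $i,j$ with $|z_i|\le n$, and all Lipschitz functions $h$ on $\cM_i$ and $f$ on $\cM_j$,
\[
\Big|\int h\cdot f\circ T^n\,d\mu-\frac{\mu(h)\mu(f)}{\varrho}\,g_{n\Sigma}(z_j-z_i)\Big|
\le\|h\|_{\rm Lip}\|f\|_{\rm Lip}\,\frac{(\ln n)^C}{n^{3/2}}.
\]
\end{theorem}

The next theorem gives the global consequences.

\begin{theorem}\label{BE}
Under Assumption \ref{Ass} there is a constant $C$ such that $P$-a.s. the following holds for every probability measure $\nu=h\mu$ whose density is Lipschitz and is supported on finitely many $\cM_i$.

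(i) There is $c_{\om,\nu}<\infty$ such that for all $n\ge2$,
\[
\sup_A\Big|\nu\big(n^{-\frac12}S_n\in A\big)-\int_Ag_\Sigma\Big|\le c_{\om,\nu}\,n^{-\frac12}(\ln n)^C,
\]
where $A$ ranges over all half-planes and all products of two intervals.

(ii) Let $\gamma_k$ be the $k$-th moment of the standard normal law. For each $k\ge1$ there is $c_{\om,\nu,k}<\infty$ such that for all $n\geq2$ and all unit vectors $\xi$,
\[
\Big|n^{-\frac k2}\int\langle\xi,S_n\rangle^kd\nu-\gamma_k\langle\Sigma\xi,\xi\rangle^{\frac k2}\Big|
\le c_{\om,\nu,k}\,n^{-\frac12}(\ln n)^{C+k}.
\]
\end{theorem}

\begin{remark}
On no table can the error in (i) be $o(n^{-1/2})$ for all $\nu$. Indeed, let $\nu$ have a smooth density supported in a small ball of $\cM_i$ which $T$ maps smoothly into $\cM_j$. The law of $S_{n+1}$ under $\nu$ is the law of $S_n+z_j-z_i$ under $T_*\nu$. After normalization this shift changes the Gaussian measure of some half-plane by an amount of order $n^{-1/2}$.
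\end{remark}

\begin{remark}
We do not determine the best power of the logarithm, and we do not identify a correction term of Edgeworth type. The finite horizon condition is used throughout, so Poisson configurations are not covered.
\end{remark}

\section{Averages over unstable curves}\label{sec3}

In Sections \ref{sec3}--\ref{sec5} the tables are deterministic. The letters $c,C$ and $\vt\in(0,1)$ denote positive constants which may change from line to line. They depend only on $\kappa$, and in Section \ref{sec53} also on $R$. Put $|i-j|=|z_i-z_j|$ and write $i\sim j$ if $|i-j|\le R_0:=20/\kappa$. Then $X_1\sim X_0$. The involution $\iota(r,\vf)=(r,-\vf)$ preserves $\mu$ and conjugates $T$ to $T^{-1}$. Hence
\begin{equation}\label{sym}
p_n(i,j):=\mu(X_0=i,\,X_n=j)=p_n(j,i).
\end{equation}

\subsection{Background on dispersing billiards}
We quote the following facts from \cite[Chapters 4 and 5]{CM}. They are stated there for compact tables, but their proofs are local and the constants depend only on $\kappa$. See \cite[Section 6.1]{DZ}, \cite{SYZ} and \cite[Section 3]{DL1} for the uniformity, and \cite{Len}, \cite{DSV} for infinite tables. No mixing or recurrence property is quoted.

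Let $\cC^u=\{\kappa\le d\vf/dr\le2/\kappa\}$ and $\cC^s=D\iota(\cC^u)$. Curves tangent to these cones are called unstable and stable. The differential $DT$ maps $\{dr\,d\vf\ge0\}$ into $\cC^u$, and $DT^k$ expands $\cC^u$ by at least $c\Lambda^k$, where $\Lambda>1$. Let $\cS_0$ be the union of $\partial\cM$ and the lines $|\vf|=\frac\pi2-k^{-2}$, $k\geq k_0$, which cut $\cM$ into homogeneity strips. A curve is homogeneous if it lies in one strip. Put $\cS=\cS_0\cup T^{-1}\partial\cM$. Inside each $\cM_i$ the set $T^{-1}\partial\cM$ consists of a bounded number of stable curves.

A pair $\ell=(W,\rho)$ is a homogeneous unstable curve $W$ with a probability density $\rho$ with respect to length $m$. We write $|W|=m(W)$, and $P_\ell$, $E_\ell$ for the probability and the expectation. The pair is \emph{regular} if the Lipschitz constant of the slope of $W$ and the $\frac13$-H\"older constant of $\ln\rho$ are at most $C_0$, a fixed large constant. This notion does not depend on the table. The set $\bigcup_{j\le k}T^{-j}\cS_0$ cuts $W$ into arcs of length at most $C\Lambda^{-k}$, the \emph{$k$-cylinders}. Conditioning on the $k$-cylinder of $x$ and applying $T^k$ gives a pair $\ell_k=\ell_k(x)=(W_k,\rho_k)$. The pairs obtained in this way from regular ones, with $k\ge0$, are \emph{standard}.

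\smallskip
(B1) (Curvature and distortion, \cite[\S\S4.6, 5.6]{CM}.) Standard pairs satisfy the two bounds defining regular pairs with a larger constant. There is $k_1$ such that $\ell_k$ is regular whenever $\ell$ is standard and $k\ge k_1$.

(B2) (Growth lemma, \cite[\S5.9]{CM}.) If $\ell$ is standard and $r_k(x)$ is the distance from $T^kx$ to the ends of $W_k$, then $P_\ell(r_k<t)\le C(1+\vt^k/|W|)\,t$.

(B3) (Invariant manifolds, \cite[\S\S4.11--4.12, 5.1--5.6]{CM}.) The maximal homogeneous stable manifolds $W^s(x)$ are disjoint stable curves, $TW^s(x)\subset W^s(Tx)$, and $W^s(x)$ extends at least $c\inf_{k\geq0}\Lambda^kd(T^kx,\cS)$ on both sides of $x$. The curves $W^u(x)=\iota W^s(\iota x)$ form a measurable partition. With the conditional measures of $\mu$ they are regular pairs $\ell(x)$, and $\ell(x)_k(x)=\ell(T^kx)$.

(B4) (Holonomy, \cite[\S\S4.9, 5.7--5.8]{CM}.) The partially defined holonomy $\hol:W\to W'$ along stable manifolds between two standard curves is absolutely continuous. Its Jacobian satisfies $|\ln J\hol(x)|\le C(|x-\hol x|^{1/3}+\alpha)$, where $\alpha$ is the angle between the tangents at $x$ and $\hol x$. Suppose the curves are shorter than some constant, and $x,y$ lie in the domain of $\hol$ and in one $k$-cylinder. Then $\hol x,\hol y$ lie in one $k$-cylinder, and $|\ln J\hol(x)-\ln J\hol(y)|\le C\vt^k$.
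\smallskip

We record some consequences. By (B2),
\begin{equation}\label{neg}
E_\ell|W_k|^{-\frac12}\le C(1+\vt^k/|W|)^{\frac12}.
\end{equation}
After increasing $k_1$ we can therefore fix $\delta_0>0$ such that $E_\ell|W_{k_1}|^{-1/4}\le\frac12|W|^{-1/4}$ when $|W|<\delta_0$. Let $\tau$ be the first positive multiple of $k_1$ with $|W_\tau|\ge\delta_0$. Then $\ell_\tau$ is regular, and by iteration
\begin{equation}\label{tau}
P_\ell(\tau\ge k)\le C\vt^k|W|^{-\frac14}.
\end{equation}
Next set
\[
D(x)=\inf_{k\geq0}\Lambda^{k/2}d(T^kx,\cS)\le\pi/2 .
\]
The curve $W^s(x)$ extends at least $cD(x)$ on both sides of $x$, and $D$ is $C$-Lipschitz along stable manifolds. By transversality, the $t$-neighborhood of $\cS$ occupies a fraction at most $C\min(1,t/|W_k|)$ of $W_k$. So (B2) gives, for standard $W$,
\begin{equation}\label{Dtail}
m\{x\in W:d(T^kx,\cS)<t\}\le Ct,\qquad m(W\cap\{D<t\})\le Ct.
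\end{equation}
Foliate each strip by unstable segments, and recall that $\cos\vf\le k^{-2}$ on the $k$-th strip. We obtain the first of the following bounds, and the second follows from it by time reversal:
\begin{equation}\label{Dmu}
\mu(\cM_i\cap\{D<t\})\le Ct,\qquad\int_{\cM_i}|W^u(x)|^{-\frac12}d\mu\le C.
\end{equation}

\subsection{Comparison of two curves}

\begin{lemma}\label{Coup}
There is $a\in(0,1)$ with the following property. Let $0<\delta\le1$ and let $W,W'$ be standard curves of length at most $a$, at Hausdorff distance at most $a\delta$. Put $\psi=\min(1,(D/\delta-1)_+)$ on the domain of $\hol$ and $\psi'=(\psi/J\hol)\circ\hol^{-1}$ on its range, and extend both by zero. Then $|x-\hol x|\le Ca\delta$, and $\psi=1$ outside a set of length $C\delta$. Moreover, for every $k$ each of $\psi,\psi'$ is within $C\vt^k/\delta$ in $L^1(m)$ of a function which is constant on $k$-cylinders.
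\end{lemma}

\begin{proof}
Prolong both curves by unstable segments. By transversality of the cones, a stable curve joining a point of $W$ to the prolonged $W'$ has length at most $Ca\delta$. If $a$ is small, the stable manifold of every $x\in W$ with $D(x)\geq\delta/2$ reaches the prolonged $W'$. The resulting map preserves order, since stable manifolds do not cross. Hence there is an arc $I\subset W$ such that a point with $D\ge\delta/2$ is in the domain of $\hol$ exactly when it is in $I$, and such points outside $I$ are within $C\delta$ of the ends of $W$. With (\ref{Dtail}) this proves the first two claims. There is a similar arc $I'\subset W'$ for $\hol^{-1}$.

We prove the last claim for $\psi'$; the same argument applies to $\psi$. Since $\psi'$ is bounded, we may assume that $\Lambda^{-k/4}/\delta$ is small. Remove from $W'$ the $k$-cylinders containing the ends of $I'$, and all $x'$ with $\Lambda^{j/2}d(T^jx',\cS)<3$ for some $j\ge k/2$. By (\ref{Dtail}) the removed length is at most $C\Lambda^{-k/4}$. At a remaining point, and at its $\hol$-preimage if there is one, the infimum defining $D$ is attained with $j<k/2$.

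Let $x',y'$ be remaining points of one $k$-cylinder, with $\psi'(x')>0$. Since $|T^jx'-T^jy'|\le C\Lambda^{j-k}$ for $j\leq k$, we have $|D(x')-D(y')|\le C\Lambda^{-k/4}$. Also $D(x')\geq\delta-Ca\delta$. So $D(y')\ge\delta/2$ and $y'\in I'$, and $\hol^{-1}y'$ is defined. By (B4) the two preimages lie in one $k$-cylinder, so the values of $D$ at them also differ by at most $C\Lambda^{-k/4}$. With the regularity of $J\hol$ this gives $|\psi'(x')-\psi'(y')|\le C\vt^k/\delta$.
\end{proof}

A \emph{future function} is a bounded real Borel function which is constant on each stable manifold. Examples are the bounded functions of $X_0,\dots,X_n$. If $F$ is a future function then so is $F\circ T$. On a standard pair let $E_k$ be the conditional expectation on $k$-cylinders, and put
\[
N_\ell(F)=\sum_{k\ge0}\vt_0^k\,\|E_{k+1}F-E_kF\|_{L^2(\ell)}.
\]

\begin{lemma}\label{Comp}
If $\vt_0\in(\Lambda^{-1/3},1)$ is close enough to $1$, then the following holds for all future functions $F$.

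(i) If $\ell$ and its translate $\ell+y$ are regular pairs and $|y|\le c|W|$, then
\[
|E_\ell F-E_{\ell+y}F|\le C|y|^{\frac1{12}}|W|^{-\frac12}\big(N_\ell(F)+N_{\ell+y}(F)\big).
\]

(ii) Let $\ell,\ell'$ be standard and $0<\delta\le1$. Suppose that the set of $x\in W$ for which $D(x)\ge2\delta$ and $W^s(x)$ meets $W'$ within distance $a\delta/10$ of $x$ has length at least $b>0$. Then $|E_\ell F-E_{\ell'}F|\le C_{\delta,b}(N_\ell(F)+N_{\ell'}(F))$.
\end{lemma}

\begin{proof}
In both cases we find bounded $p,p'\geq0$ such that $E_\ell(pF)=E_{\ell'}(p'F)$ for all future functions, where $\ell'=\ell+y$ in (i). Then
\[
E_\ell(p)\,|E_\ell F-E_{\ell'}F|\le|\Cov_\ell(p,F)|+|\Cov_{\ell'}(p',F)|,
\]
and by orthogonality of martingale differences
\begin{equation}\label{cov}
|\Cov_\ell(p,F)|\le\sum_{k\ge0}\|p-E_kp\|_{L^2(\ell)}\|E_{k+1}F-E_kF\|_{L^2(\ell)}.
\end{equation}

(i) Cut $W$ into a bounded number of arcs of length at most $a$, and apply Lemma \ref{Coup} to each arc and its translate, with $\delta=|y|/a$. Take $p=\psi$ and $p'=\psi'\cdot(\rho\circ\hol^{-1})/\rho(\cdot-y)$. Their common mean is at least $1-C|y|/|W|\geq\frac12$, and by (B4) both are at most $1+C|y|^{1/3}$. So both are within $C|y|^{1/3}/|W|$ of $1$ in $L^1$. The logarithms of $\rho\circ\hol^{-1}$ and $\rho(\cdot-y)$ vary by at most $C\Lambda^{-k/3}$ on a $k$-cylinder. Hence
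\[
\|p'-E_kp'\|^2_{L^2(\ell')}\le C|W|^{-1}\min(|y|^{\frac13},\vt^k/|y|)\le C|W|^{-1}|y|^{\frac16}\vt^{\frac k8},
\]
and likewise for $p$.

(ii) Choose an arc $V\subset W$ of length at most $a\delta/10$ containing a part of the given set of length at least $c\delta b$. Let $V'\subset W'$ be the smallest arc containing the holonomy image of this part. Lemma \ref{Coup} applies to $V,V'$. Take $p=\psi/\rho$ and $p'=\psi'/\rho'$. Then $E_\ell p\ge c\delta b$. Both $W$ and $W'$ have length at least $cb$, so $\|p-E_kp\|_{L^2(\ell)}^2\le C_{\delta,b}\vt^k$, and likewise for $p'$.
\end{proof}

\section{A Poincar\'e inequality for the collision map}\label{sec4}

Let $\cF$ be the $\sigma$-algebra of the partition into unstable manifolds. For a future function $F$ put
\[
U_n(\ell)=E_\ell(F\circ T^n),\qquad u_n(x)=U_n(\ell(x)).
\]
Thus $u_n=E_\mu(F\circ T^n|\cF)$ and $u_{n+1}=E_\mu(u_n\circ T|\cF)$. For any function $u$, let $\bar u(i)$ be its $\mu$-average on $\cM_i$. The energy dissipated on $\cM_i$ is
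\[
e_n(i)=\int_{\cM_i}|u_n\circ T-u_{n+1}|^2d\mu=\int_{\cM_i}(u_n^2\circ T-u_{n+1}^2)\,d\mu.
\]
Set $\sigma_n(i)=e_n(i)^{1/2}+\one_{\{n=0\}}\sup_{\cM_i}|F|$. For $n\ge1$ we measure the oscillation of $u_n$ by
\begin{align*}
H_n(i)&=\sup\big\{|W|^{\frac14}|U_n(\ell)-\bar u_n(i)|:\ \ell\text{ is a standard pair in }\cM_i\big\},\\
J_n(i)&=\max_{j\sim i}\big(|\bar u_n(i)-\bar u_n(j)|+|\bar u_n(i)-\bar u_{n-1}(j)|\big).
\end{align*}
For an array $A=(A_n(i))$ define
$(\cK_\vt A)_n(i)=\sum_{k=0}^n\sum_j\vt^{k+|i-j|}A_{n-k}(j)$.

\begin{proposition}\label{Key}
There are $\vt_1\in(0,1)$ and $C$ such that for every table and every future function,
\[
H_n(i)+J_n(i)\le C\,G_n(i)\quad(n\geq1),\qquad\text{where}\quad G:=(\cK_{\vt_1}\sigma^2)^{\frac12}.
\]
\end{proposition}

We need two lemmas.

\begin{lemma}\label{Graph}
If $i\sim j$, then $i$ and $j$ are joined by paths of both parities and of length at most $C$, each step $(l,l')$ of which satisfies $p_1(l,l')\ge c$.
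\end{lemma}

\begin{proof}
The number $p_1(l,l')$ is the Crofton measure of the directed lines containing a free flight from $B_l$ to $B_{l'}$. The lines meeting $B_i$ and later $B_j$ have measure at least $c$, and they cross the intermediate scatterers in a bounded number of possible orders. One of these orders gives a path.

To change the parity we find a triangle through $i$. At each point of $\partial B_i$ inflate an externally tangent disk until it touches another scatterer. If that scatterer were always unique, it would be locally constant and so constant. This is impossible, because for any given scatterer some of the disks lie in a half-plane disjoint from it. So some disk of radius at most $1/\kappa$, whose interior meets no scatterer, touches $B_i$ and two other scatterers. The three points of contact are at least $\kappa$ apart. The chords joining them are uniformly transversal free flights which keep a distance $c$ from the remaining scatterers, and each gives $p_1\ge c$.
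\end{proof}

The next lemma is the uniform form of local ergodicity. For $n\geq1$ put
\[
\cN_n(i)=\sum_{s=-1}^1\sum_{j\sim i}\Big(\int_{\cM_j}N_{\ell(x)}(F\circ T^{n+s})^2d\mu(x)\Big)^{\frac12}.
\]

\begin{lemma}\label{Erg}
For every $\gamma>0$ there is $C_\gamma$ such that for all tables, all $F,n,i$, and any median $\mathfrak m$ of $u_n$ on $\cM_i$,
\[
\mu\big(\cM_i\cap\{|u_n-\mathfrak m|>C_\gamma\cN_n(i)\}\big)\le\gamma.
\]
\end{lemma}

\begin{proof}
Suppose not. After affine changes of $F$ we obtain a sequence of examples, indexed by $\nu$, in which $\cN_n(i)\to0$ while the measures of $\{u_n\le0\}$ and $\{u_n\ge1\}$ in $\cM_i$ are bounded below. We may assume that $z_i=0$ and that the scatterers $j\sim i$ converge in $C^2$. We work in local coordinates $(r,\vf)$ on these scatterers. For $s=-1,0,1$ let $g^s_\nu$ be the truncation of $u_{n+s}$ to $[0,1]$. In Steps 1--3, $g_\nu$ is any one of these three functions.

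\emph{Step 1.} Fix $\delta\in(0,1]$. Let $V=V_\nu$ and $V'=V_\nu'$ be sets such that for all $x\in V$ and $y\in V'$ we have $D(x)\ge2\delta$, and $W^s(x)$ meets $W^u(y)$ within distance $a\delta/10$ of $x$. We claim that
\begin{equation}\label{star}
\iint_{V\times V'}|g_\nu(x)-g_\nu(y)|\,d\mu(x)\,d\mu(y)\to0.
\end{equation}
By (\ref{Dmu}), the points $x\in V$ with $m(V\cap W^u(x))<b$ have measure at most $Cb^{1/2}$. For the other points, Lemma \ref{Comp}(ii) bounds the integrand by $C_{\delta,b}(N_{\ell(x)}+N_{\ell(y)})(F\circ T^{n+s})$, whose integral tends to $0$. Now let $b\to0$.

\emph{Step 2.} Let $\cR_\ve=\{\min(D,D\circ\iota)\ge C_1\ve\}$, with $C_1$ a large constant. If $x,y\in\cR_\ve$ and $|x-y|\le4\ve$, then $W^s(x)$ meets $W^u(y)$ within distance $C\ve\leq aC_1\ve/20$ of $x$. So (\ref{star}) applies when $V=V'$ is the intersection of $\cR_\ve$ with a disk of radius $2\ve$. By (\ref{Dmu}) the complement of $\cR_\ve$ has measure $O(\ve)$ in each $\cM_j$. Hence, for $x$ in a compact set $K$ away from $\partial\cM$ and for small $\ve$,
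\[
\limsup_{\nu\to\infty}\ \ve^{-2}\iint_{x\in K,\,|x-y|<\ve}|g_\nu(x)-g_\nu(y)|\,dx\,dy\le C_K\ve.
\]
For large $\nu$, the mollification of $g_\nu$ at scale $\ve$ is therefore $O(\ve)$-close to $g_\nu$ in $L^1(K)$, and its gradient is $O(1)$ in $L^1(K)$. So along a subsequence $g_\nu\to g$ in $L^1$, and $g$ has locally bounded variation. By the coarea formula we can fix $\lambda\in(0,1)$ such that, for all three values of $s$, the set $\{g^s=\lambda\}$ is null and $E^s=\{g^s>\lambda\}$ has locally finite perimeter.

\emph{Step 3.} We show that at an interior point of a strip, the blow-ups of $E=\{g>\lambda\}$ cannot converge to a half-plane whose boundary has its direction in $\cC^u\cup\cC^s$.

Suppose first that they do and that the direction is in $\cC^u$. Let $W$ be a short segment of the boundary line centered at the point. Let $W_t$ be its horizontal translate by $t$, with $t>0$ on the side of the half-plane. Let $\Pi^\pm=\bigcup_{0<t<b}W_{\pm t}$, where $b=c_1|W|$. Define $\hol_\nu$ on $W_t$, $0<t<b$, as the holonomy to $W_{t-b}$ in the $\nu$-th table, restricted to $\{D\geq2\delta\}$. Here $\delta=C_2b$, and the constant $C_2$ is so large that $|\hol_\nu x-x|\le a\delta/20$. By (\ref{Dtail}) we can fix the constant $c_1$ so small that the domain of $\hol_\nu$ covers at least half of $\Pi^+$. By (B4), $\hol_\nu$ is an injection into $\Pi^-$ which distorts area by a bounded factor.

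We claim that $g_\nu\circ\hol_\nu-g_\nu\to0$ in measure. Cover $\Pi^-$ by disjoint squares $q$ of side $\ve\ll\delta$. The sets $V=\hol_\nu^{-1}(q\cap\cR_\ve)$ and $V'=\hol_\nu V$ satisfy the hypothesis of Step 1, because $W^s(x)=W^s(\hol_\nu x)$. If their areas stay bounded below, (\ref{star}) shows that $g_\nu$ is $o(1)$-close in $L^1$ to one and the same constant on both. So in any case $\int_V|g_\nu\circ\hol_\nu-g_\nu|\to0$. The sets $V$ cover the domain up to area $O(\ve)$, and the claim follows.

Since $\{g=\lambda\}$ is null, the area of $\{g_\nu>\lambda\ge g_\nu\circ\hol_\nu\}$ tends to $0$. Therefore
\[
\area(\Pi^+\setminus E)+C\area(\Pi^-\cap E)\ge\tfrac12\area(\Pi^+).
\]
As $|W|\to0$ this contradicts the convergence of the blow-ups. For a direction in $\cC^s$ we use the holonomy along unstable manifolds, for which $g_\nu\circ\hol_\nu=g_\nu$ exactly.

\emph{Step 4.} Let $T$ now denote the collision map of the limit scatterers. In the interior of $\cM_i$, away from finitely many stable $C^1$ curves, it is a local $C^1$ diffeomorphism and a locally uniform limit of the measure preserving maps $T_\nu$. The same holds for $T^{-1}$ with unstable curves. The terms with $k=0$ in $\cN_n(i)$ show that $g^{-1}\circ T=g^0$ and $g^1\circ T^{-1}=g^0$ a.e. on $\cM_i$.

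Both $E^0$ and its complement have positive measure in $\cM_i$, whose interior is connected. By De Giorgi's theorem \cite[Section 3.5]{AFP}, the reduced boundary of $E^0$ is a rectifiable set of positive length, at each point of which the blow-ups converge to a half-plane. Suppose that on a part of positive length its tangent satisfies $dr\,d\vf\ge0$. This part meets every stable $C^1$ curve in zero length, since two rectifiable sets have the same tangent at almost all common points. So it contains a point $x\notin T^{-1}\cS_0$. Then $Tx$ is interior to a strip, and the blow-ups of $E^{-1}$ at $Tx$ converge to a half-plane with boundary direction in $\cC^u$. This contradicts Step 3. The case $dr\,d\vf\le0$ is excluded in the same way, using $T^{-1}$ and $E^1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Key}]
Put $Z_n=H_n+J_n$ for $n\ge1$ and $Z_0=\sigma_0$. This array is bounded. We write $\cK$ for $\cK_\vt$, where $\vt$ may increase from line to line but does not depend on the parameters $\gamma,t$ below. A product of two such operators is at most a constant times a third.

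For a standard pair $\ell$ in $\cM_i$ and $0\le k<n$ we have $E_k(F\circ T^n)=U_{n-k}(\ell_k)$, and
\begin{equation}\label{chain}
|U_{n-k}(\ell_k)-\bar u_n(i)|\le|U_{n-k}(\ell_k)-\bar u_{n-k}(X_k)|+\sum_{l<k}J_{n-l}(X_l).
\end{equation}
The first term on the right is at most $|W_k|^{-1/4}H_{n-k}(X_k)$. For $k\ge n$ we use instead that $|F\circ T^n|\le\max_{|j-i|\le R_0n}\sigma_0(j)$ on $\cM_i$. Since $|X_k-i|\le R_0k$, (\ref{neg}) gives the first of the bounds
\begin{equation}\label{Nb}
N_\ell(F\circ T^n)\le C|W|^{-\frac14}(\cK Z)_n(i),\qquad\cN\le C\cK\sigma.
\end{equation}
The second follows from the invariance of $\mu$, because on the pairs $\ell(x)$ the $k$-th martingale difference of $F\circ T^n$ is $(u_{n-k-1}\circ T-u_{n-k})\circ T^k$ for $k<n$.

Let $I_n(i)=\int_{\cM_i}|u_n-\bar u_n(i)|d\mu$. By (\ref{Dmu}), the $L^2(\cM_i)$ distance from $u_n$ to its mean, and so also to its median, is at most $CH_n(i)$. Lemma \ref{Erg} and the Cauchy--Schwarz inequality give
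\begin{equation}\label{Ib}
I\le C\gamma^{\frac12}Z+C_\gamma\cK\sigma,
\end{equation}
the case $n=0$ being trivial. If $p_1(l,l')\ge c$, then integration over $\{X_0=l,X_1=l'\}$ yields
\[
|\bar u_n(l)-\bar u_{n-1}(l')|\le C\big(I_n(l)+e_{n-1}(l)^{\frac12}+I_{n-1}(l')\big).
\]
By (\ref{sym}) the same holds with $l,l'$ exchanged. Following the paths of Lemma \ref{Graph} and alternating the times $n$ and $n-1$, we get
\begin{equation}\label{Jb}
J\le C\cK(I+\sigma).
\end{equation}

Let $Y_n(i)$ be the supremum of $|U_n(\ell)-\bar u_n(i)|$ over regular pairs in $\cM_i$ with $|W|\ge\delta_0$. Average the horizontal translates of such a pair by at most $t$, with a smooth weight. This gives a probability measure $\Psi\mu$, where $\Psi\le C_t$ and $\Psi$ is $\frac13$-H\"older with constant $C_t$, except for jumps across two horizontal lines. On the pairs $\ell(x)$ we thus have $\|\Psi-E_k\Psi\|_{L^2(\mu)}\le C_t\Lambda^{-k/3}$, and (\ref{cov}) gives $|\int\Psi\cdot(F\circ T^n-u_n)d\mu|\le C_t\cN_n(i)$. By Lemma \ref{Comp}(i) and (\ref{Nb}),
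\begin{equation}\label{Yb}
Y\le Ct^{\frac1{12}}\cK Z+C_t(I+\cK\sigma).
\end{equation}
Finally, apply (\ref{chain}) at the stopping time $k=\tau$ when $\tau<n$, and the supremum bound when $\tau\geq n$. By (\ref{tau}),
\begin{equation}\label{Hb}
H\le C\cK(Y+J+\sigma),\qquad\text{where }Y_0=J_0=0.
\end{equation}

Given $\ve>0$, choose first $t$ and then $\gamma$ small. Then (\ref{Ib})--(\ref{Hb}) give $Z\le\ve\cK_\vt Z+C_\ve\cK_\vt\sigma$, with $\vt$ independent of $\ve$. Let $\vt_1=\vt^{1/2}$, so that $\cK_{\vt_1}\cK_\vt\le C\cK_{\vt_1}$. Applying $\cK_{\vt_1}$ and taking $\ve$ small we obtain $Z\le\cK_{\vt_1}Z\le C\cK_{\vt_1}\sigma\le CG$.
\end{proof}

\section{Estimates of the transition probabilities}\label{sec5}

A future function is \emph{elementary} if $|F|\le1$ and $F$ vanishes outside one $\cM_j$. When needed we display the dependence on $F$ by a superscript, and the superscript $j$ stands for $F=\one_{\cM_j}$. For $y\in\bbZ^2$ let $[y]$ be the scatterer whose barycenter is nearest to $y$, with ties broken lexicographically. Put
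\[
k_n(i,j)=\frac{p_n(i,j)}{\mu_i\mu_j}=\frac{\bar u^j_n(i)}{\mu_j},\qquad k_n(x,y)=k_n([x],[y])\quad(x,y\in\bbZ^2).
\]
The graph defined by $\sim$ has bounded degree, and $y\mapsto[y]$ is a rough isometry from $\bbZ^2$ to it. So it satisfies the Nash inequality $\|\phi\|_2^2\le C\|\nabla\phi\|_2\|\phi\|_1$, where $|\nabla\phi|(i)=\max_{j\sim i}|\phi(j)-\phi(i)|$. It also satisfies the Poincar\'e inequalities on disks and annuli, with the gradient taken on a boundedly enlarged set.

\subsection{Decay estimates}
We identify a function $\phi$ of the scatterer with $\phi(X_0)$. Let $\cM_i^+=\bigcup_{j\sim i}\cM_j$ and
\[
\cD_i(u)=\min_{b\in\bbR}\|u-b\|^2_{L^2(\cM_i^+)},\qquad\cD(u)=\sum_i\cD_i(u).
\]
By Proposition \ref{Key} and (\ref{Dmu}), for all $n\geq0$,
\begin{equation}\label{DG}
\cD_i(u_n)\le C\sum_{j\sim i}G_n(j)^2.
\end{equation}
Suppose that $\phi$ or $u$ is supported on finitely many scatterers. By the invariance of $\mu$ and (\ref{sym}),
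\begin{align*}
\int\phi\,(u\circ T-u)\,d\mu={}&\int(\phi\circ T^{-1}-\phi)(u-\bar u)\,d\mu\\
&-\frac12\sum_{i,j}p_1(i,j)(\phi(i)-\phi(j))(\bar u(i)-\bar u(j)).
\end{align*}
The absolute value is at most $C\sum_i|\nabla\phi|(i)\min_b\|u-b\|_{L^1(\cM_i^+)}$. Applying this to $u^2$ we get
\begin{equation}\label{flux}
\Big|\int\phi\,(u^2\circ T-u^2)\,d\mu\Big|\le C\sum_i|\nabla\phi|(i)\,\cD_i(u)^{\frac12}\|u\|_{L^2(\cM_i^+)}.
\end{equation}
Applying it with $\phi=\bar w$, and using $\|w-\bar w\|_2^2\le\cD(w)$ and $\|u\circ T-u\|_2^2\le C\cD(u)$, we get
\begin{equation}\label{sector}
\Big|\int w\,(u\circ T-u)\,d\mu\Big|\le C\cD(w)^{\frac12}\cD(u)^{\frac12}.
\end{equation}

\begin{proposition}\label{Decay}
For $n\geq1$ we have $k_n(i,j)\le Ce^{-c|i-j|^2/n}$. If $F$ is elementary and $w_n=u_{n+1}-u_n$, then
\[
\|u_n\|_2\le Cn^{-\frac12},\qquad\|w_n\|_2\le Cn^{-\frac32},\qquad\sum_iG_n(i)^2\le Cn^{-2}.
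\]
\end{proposition}

\begin{proof}
Take $F=\one_{\cM_j}$ and $\phi(i)=e^{\gamma|i-j|}$ with $0<\gamma\le c$, and put $a_n=\int\phi u_n^2d\mu$. By (\ref{flux}) and (\ref{DG}),
\[
a_{n+1}-a_n+\sum_i\phi(i)e_n(i)\le C\gamma\,a_n^{\frac12}\Big(\sum_i\phi(i)G_n(i)^2\Big)^{\frac12}.
\]
By the definition of $G$ we have $\sum_{k<n}\sum_i\phi G_k^2\le C+C\sum_{k<n}\sum_i\phi e_k$. Summing over time and absorbing the energy, we obtain $a_n\le C+C\gamma^2\sum_{k<n}a_k$. So $a_n\leq Ce^{C\gamma^2n}$ and $k_n(i,j)^2\le Ce^{C\gamma^2n-\gamma|i-j|}$. Only the case $|i-j|\le R_0n$ matters, and we take for $\gamma$ a small multiple of $|i-j|/n$.

Now let $F$ be elementary. Since $\sum_ie_n(i)=\|u_n\|_2^2-\|u_{n+1}\|_2^2$, the norms $\|u_n\|_2$ do not increase, and (\ref{DG}) gives
\begin{equation}\label{sumD}
\sum_{n\ge2m}\cD(u_n)\le C\|u_m\|_2^2+C\vt^m.
\end{equation}
Both statements also hold for $w_n$, which is the sequence associated with $F\circ T-F$. As $\|u_n\|_1$ and $\cD(u_n)$ are bounded, Nash's inequality gives $\|u_n\|_2^4\le C\cD(u_n)$. Hence $b_m=m\|u_m\|_2^2$ satisfies $b_{4m}^2\le Cb_m+C$. So $b_m$ is bounded along the powers of $4$, and by monotonicity of the norms for all $m$.

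By (\ref{sector}), $\|w_n\|_2^2=\int w_n(u_n\circ T-u_n)d\mu\le C\cD(w_n)^{1/2}\cD(u_n)^{1/2}$. Summing over $2m\le n\le4m$ and using (\ref{sumD}) we get $m\|w_{4m}\|_2^2\le Cm^{-1/2}(\|w_m\|_2+\vt^m)$. Thus $m^{3/2}\|w_m\|_2$ satisfies the same recursive inequality as $b_m$, and is bounded. Finally,
\[
\sum_ie_n(i)\le\|u_n\circ T-u_n\|_2^2=-2\int u_nw_n\,d\mu\le Cn^{-2},
\]
which gives the bound on $G$.
\end{proof}

\subsection{Improvement of regularity}
The next result turns a Lipschitz bound above some scale $r_*$ into a bound at scale one. The gain $r_*^{-\beta}$ is essential.

\begin{proposition}\label{Reg}
There is $\beta\in(0,\frac12)$ with the following property. Let $F$ be elementary, $n\ge2$ and $A,r_*\ge1$, and suppose that
\[
|\bar u_n([y])-\bar u_n([y'])|\le A(r_*+|y-y'|)\,n^{-\frac32}\qquad\text{for all }y,y'\in\bbZ^2.
\]
Then $\sup_iG_n(i)\le C_A(\ln n)^2\,r_*^{1-\beta}n^{-3/2}$.
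\end{proposition}

\begin{proof}
We may assume that $n$ is large. Fix $i$, put $L=(\ln n)^2$ and
\[
E(r)=n^3\sum_{|l-i|\le r}\int_{\cM_l}|u_n\circ T-u_n|^2d\mu.
\]
We have $e_{n-k}(l)\le\int_{\cM_l}|u_{n-k}\circ T-u_{n-k}|^2d\mu$, and $\|u_n-u_{n-k}\|_2\le Ckn^{-3/2}$ for $k\le n/2$. In the sums defining $G_n^2$, the terms with $k>n/2$ or with distance at least $L$ contribute $O(n^{-3})$ in total. So for $r\ge L$,
\begin{equation}\label{local}
\begin{split}
n^3\sum_{|l-i|\le5r}G_n(l)^2&\le C(E(6r)+1),\\
n^3\sum_{2r\le|l-i|\le5r}G_n(l)^2&\le C(E(6r)-E(r)+1).
\end{split}
\end{equation}
Let $\phi$ be a cutoff equal to $1$ for $|l-i|\le3r$ and to $0$ for $|l-i|\ge4r$, with $|\nabla\phi|\le C/r$. Let $v=n^{3/2}(u_n-b)$, where $b$ is a constant. Since $\phi v$ is $\cF$-measurable,
\[
\int\phi\,(v\circ T-v)^2d\mu=\int\phi\,(v^2\circ T-v^2)\,d\mu-2n^{\frac32}\int\phi\,v\,w_n\,d\mu.
\]
Let $\|v\|_{\rm a}$ and $\|v\|_{\rm d}$ be the $L^2$ norms over the $2R_0$-neighborhoods of the annulus $3r\le|l-i|\le4r$ and of the disk $|l-i|\le4r$. By (\ref{DG}), (\ref{flux}), (\ref{local}) and Proposition \ref{Decay},
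\begin{equation}\label{cacc}
E(r)\le Cr^{-1}\|v\|_{\rm a}\big(E(6r)-E(r)+1\big)^{\frac12}+C\|v\|_{\rm d}.
\end{equation}

First let $r\ge r_1:=r_*+L$, and take $b=\bar u_n([y])$ with $y$ nearest to $z_i$. The hypothesis and (\ref{local}) give $\|v\|_{\rm a}\leq\|v\|_{\rm d}\le C_Ar^2+C(E(6r)+1)^{1/2}$. So the finite number $\chi=\sup_{r\ge r_1}E(r)/r^2$ satisfies $\chi\le C_A(\chi^{1/2}+1)+C\chi/L$. Thus $\chi\le C_A$.

Next let $r\ge L$, and take for $b$ the mean of $u_n$ over the annulus. By the Poincar\'e inequalities and (\ref{local}), $\|v\|_{\rm a}^2\le Cr^2(E(6r)-E(r)+1)$ and $\|v\|_{\rm d}^2\le Cr^2(E(6r)+1)$. Now (\ref{cacc}) gives
\[
E(r)\le C\big(E(6r)-E(r)\big)+\tfrac12E(6r)+Cr^2,
\]
and so $E(r)\le6^{-2\beta}E(6r)+Cr^2$ for some $\beta\in(0,\frac12)$ depending only on $\kappa$. Iterating until the radius exceeds $r_1$ we obtain $E(6L)\le C_AL^{2\beta}r_1^{2-2\beta}\le C_AL^2r_*^{2-2\beta}$. It remains to use (\ref{local}) with $r=L$.
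\end{proof}

\subsection{Comparison of two tables}\label{sec53}
Fix a large integer $N$, and put $L=\lceil(\ln N)^2\rceil$, $\ve=N^{-120}$ and $R'=R+3R_0$. For an elementary $F$, a point $v\in\bbR^2$ and $0\leq n\le N$ let
\[
\widehat G_n(v)=\sum_{0\le k\le\min(L,n)}\ \sum_{|z_l-v|\le2R_0L}G_{n-k}(l).
\]
By Proposition \ref{Decay},
\begin{equation}\label{Ghat}
\Big(\sum_v\widehat G_n(v)^2\Big)^{\frac12}\le\frac{L^C}{n+1},
\end{equation}
whether $v$ ranges over $\bbZ^2$ or over the barycenters. Let $\eta$ be the uniform probability density on $\{s(1,1)+t(1,-1):|s|,|t|\le\ve\}$. Functions on $\cM_l$ are extended by zero to $\partial B_l\times\bbR$ before being convolved with $\eta$.

\begin{lemma}\label{Dual}
(i) Let $F$ be elementary and $|z_l-v|\le R'$. Let $\psi$ be a function of $(X_0,X_1)$ with $|\psi|\le1$, and let $\bar b$ be a convex combination of the numbers $\bar u_n(l')$, $|z_{l'}-v|\le R'$. Then $b=\one_{\cM_l}\psi\cdot(F\circ T^n-\bar b)$ satisfies $|b*\eta|\le C\widehat G_n(v)+CN^{-10}$ outside a set of area $C\ve^{2/3}$.

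(ii) Let $B_l$ belong to two tables $Q,Q'$. Let $a,b$ be Borel functions on $\cM_l$ bounded by $2$, with $a$ constant on the unstable manifolds of $Q$ and $b$ constant on the stable manifolds of $Q'$. Then
\[
\Big|\int_{\cM_l}ab\,d\mu-\int_{\cM_l}(a*\eta)(b*\eta)\,d\mu\Big|\le CN^{-10}.
\]
\end{lemma}

\begin{proof}
(i) If $n\le L$, then either $b=0$, or the scatterer $j$ supporting $F$ is within $2R_0L$ of $v$ and $|b|\le2G_0(j)\le2\widehat G_n(v)$. Let $n>L$. The $C\ve$-neighborhood of $\cS_0$ has area $O(\ve^{2/3})$. Outside it, $b*\eta$ is an average of the numbers $E_\ell b$ over regular pairs of length comparable to $\ve$. For these pairs $P_\ell(\tau>L)\le CN^{-10}$ by (\ref{tau}). Condition on the $\tau$-cylinder, on which $\psi$ is constant. If $\tau\le L$, then (\ref{chain}) and Proposition \ref{Key} give $|U_{n-\tau}(\ell_\tau)-\bar u_n(l)|\le C\widehat G_n(v)$. Also $|\bar u_n(l)-\bar b|\le C\widehat G_n(v)$.

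(ii) Let $|y|\le C\ve$ and let $\ell=\ell(x)$ be an unstable manifold of $Q$. We claim that
\[
|E_\ell\,b(\cdot+y)-E_\ell\,b|\le C\ve^{\frac1{12}}|W|^{-\frac12}.
\]
This is trivial if $|W|\le\ve^{1/6}$. Otherwise remove arcs of length $C\ve$ from the ends of $W$, so that the translate by $y$ is homogeneous. Then apply Lemma \ref{Comp}(i) in the table $Q'$, noting that $N_\ell(b)\le C$. This is legitimate because regularity of a pair does not depend on the table.

Since $a$ is constant on $W$, (\ref{Dmu}) gives $|\int a\cdot(b(\cdot+y)-b)\,d\mu|\le C\ve^{1/12}$. Average over $y$ with the density $\eta*\eta$. As $\eta$ is even and $\cos\vf$ is Lipschitz, one convolution can be moved to $a$ at the cost $O(\ve)$.
\end{proof}

Since $\eta$ is invariant under $\iota$, part (i) with $\psi=1$ also applies to $\one_{\cM_i}\circ T^{-t}-\bar a$, where $\bar a$ is a convex combination of the numbers $\bar u^i_t(l')$. Let primes refer to $Q'$. Combining the two parts we obtain
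\begin{equation}\label{bil}
\Big|\int_{\cM_l}\psi\,(\one_{\cM_i}\circ T^{-t}-\bar a)(\one_{\cM_j}\circ T'^s-\bar b)\,d\mu\Big|
\le C\,\widehat G^{\,i}_t(v)\,\widehat G'^{\,j}_s(v)+CN^{-9}.
\end{equation}
Take here $Q'=Q$, $\psi=1$, $v=z_l$, $N=t+s$, and for $\bar a,\bar b$ the averages on $\cM_l$. Summing over the $O(N^2)$ relevant $l$ and using (\ref{Ghat}), we get an approximate Chapman--Kolmogorov equation: for $t/2\le s\le2t$,
\begin{equation}\label{CK}
\Big|k_{t+s}(i,j)-\sum_l\mu_l\,k_t(i,l)\,k_s(l,j)\Big|\le Ct^{-\frac32}.
\end{equation}
In particular, by Proposition \ref{Decay},
\begin{equation}\label{sup}
k_n(i,j)\le C/(n+1).
\end{equation}

Now fix $x,y\in\bbZ^2$ and a large $n$. For a given table let $\cJ$ be the set of scatterers $[x']$ with $x'$ within distance $3R'$ of $x$ or $y$, and put
\[
\Gamma=1+n^{\frac32}\sup\{G^j_t(l):\ j\in\cJ,\ n/4\le t\le n,\ l\text{ arbitrary}\}.
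\]

\begin{proposition}\label{Sens}
One can assign to each table numbers $A_v\geq0$, $v\in\bbZ^2$, with $\sum_vA_v^2\le(\ln n)^C$, so that the following holds. If $Q$ and $Q'$ have the same scatterers with barycenters at distance more than $R+2$ from $v$, then
\[
|k_n(x,y)-k_n'(x,y)|\le(\ln n)^Cn^{-\frac32}(\Gamma+\Gamma')(A_v+A_v').
\]
\end{proposition}

\begin{proof}
Take $N=n$ and $d=\lfloor n/2\rfloor$, and define
\begin{align*}
A_v={}&\frac{\one_{\{|v-x|\le2R_0n\}}}n+\sum_{j\in\cJ}\sum_{t=0}^n\widehat G^{\,j}_t(v)\\
&+\sum_{j\in\cJ}\ \sum_{|z_l-v|\le R'}\Big(n^{\frac12}\bar u^j_d(l)+n^{\frac32}\sum_{n/4\le t<n}\frac{|\bar w^j_t(l)|}{n-t}\Big).
\end{align*}
The bound on $\sum A_v^2$ follows from (\ref{Ghat}) and Proposition \ref{Decay}. If $|v-x|>2R_0n$ the two kernels agree, so we assume the opposite.

If $x$ or $y$ is within $R'+R_0$ of $v$, move it by at most $3R'$ to a lattice point which is not. By (\ref{sym}) and Proposition \ref{Key} this changes the kernels by at most $C(\Gamma+\Gamma')n^{-3/2}$. This is acceptable, because in that case the terms with $t=0$ give $A_v\geq1$. It remains to compare $p_n(i,j)$ and $p_n'(i,j)$ for scatterers $i,j\in\cJ\cap\cJ'$ at distance more than $R'$ from $v$.

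In each table, let $\Delta$ be the union of the $\cM_l$ with $|z_l-v|\le R+2R_0$, and let $\phi=1-\one_\Delta$. A flight which begins or ends outside $\Delta$ is the same in both tables. So $\psi=\phi\circ T-\phi$ is the same in both, and it is supported on common scatterers within distance $R'$ of $v$. Put
\[
a_t=\one_{\cM_i}\circ T^{-t},\quad b_s=\one_{\cM_j}\circ T'^s,\quad m_t=\int_\Delta a_t\,d\mu,\quad m'_s=\int_{\Delta'}b_s\,d\mu.
\]
The integral $\int\phi\,a_tb_{n-t}\,d\mu$ equals $p_n'(i,j)$ for $t=0$ and $p_n(i,j)$ for $t=n$. By the invariance of $\mu$, its increment from $t$ to $t+1$ is $\int\psi\,a_tb_{n-t}\,d\mu$. Invariance also gives
\[
\int\psi\,d\mu=0,\qquad\int\psi\,a_t\,d\mu=m_t-m_{t+1},\qquad\int\psi\,b_s\,d\mu=m'_s-m'_{s-1}.
\]
With $\bar a_t=m_t/\mu(\Delta)$ and $\bar b_s=m_s'/\mu(\Delta')$ we conclude that
\begin{align*}
p_n(i,j)-p_n'(i,j)={}&\sum_{t=0}^{n-1}\int\psi\,(a_t-\bar a_t)(b_{n-t}-\bar b_{n-t})\,d\mu\\
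&+\sum_{t=0}^{n-1}\bar b_{n-t}(m_t-m_{t+1})+\sum_{t=0}^{n-1}\bar a_t(m'_{n-t}-m'_{n-t-1}).
\end{align*}
Apply (\ref{bil}) to the first sum. In each term one of the times $t,n-t$ is at least $n/2$, and the corresponding factor is at most $L^C(\Gamma+\Gamma')n^{-3/2}$. The other factors add up to at most $A_v+A_v'$. The total additive error $Cn^{-8}$ is covered by the first term of $A_v$.

In the second sum we sum by parts over $t<d$, and in the third over $t\ge d$. We have $m_0=m_0'=0$, and $m_t,m'_t\le C/(t+1)$ by (\ref{sup}). So both sums are bounded in absolute value by
\[
\frac{Cm_d}n+C\sum_{n/4\le t<n}\frac{|m_{t+1}-m_t|+|m'_{t+1}-m'_t|}{n-t}.
\]
By (\ref{sym}), $m_t=\int_\Delta u^i_t\,d\mu$, and similarly for $m'_t$. Hence the last expression is at most $Cn^{-3/2}(A_v+A_v')$.
\end{proof}

\section{The local limit theorem: Proof of Theorem \ref{LLT}}\label{sec6}

From now on Assumption \ref{Ass} is in force, and constants may depend on the law of the table. We write $\tO(n^s)$ for a quantity bounded by $Cn^s(\ln(n+1))^C$. Let
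\[
K_n(y)=\bbE k_n(0,y),\qquad\Phi_n=1+n^{\frac32}\sup_{y\in\bbZ^2}|k_n(0,y)-K_n(y)|.
\]
By stationarity and (\ref{sym}), $\bbE k_n(x,y)=K_n(y-x)=K_n(x-y)$. By Propositions \ref{Key} and \ref{Decay},
\begin{equation}\label{Knorms}
\|K_n\|_1\le C,\qquad\|K_n\|_2\le Cn^{-\frac12},\qquad\|\nabla K_n\|_2\le Cn^{-1},
\end{equation}
where the norms and the gradient are those of $\bbZ^2$. The same bounds hold for $k_n(x,\cdot)$.

\subsection{Concentration of the kernel}
In (\ref{CK}), replace each scatterer $l$ with $z_l\in y'+[0,1)^2$ by $[y']$. By the Cauchy--Schwarz inequality and Propositions \ref{Key} and \ref{Decay},
\[
k_{t+s}(0,y)=\sum_{y'}\pi(y')\,k_t(0,y')\,k_s(y,y')+O(t^{-\frac32}).
\]
Replace the two kernels on the right by their means, one after the other, using the $\ell^1$ bound on the other factor. Taking expectations we get, for $t/2\le s\le2t$,
\begin{equation}\label{semi}
\|K_{t+s}-\varrho\,K_t*K_s\|_\infty\le C(\bbE\Phi_t+\bbE\Phi_s)\,t^{-\frac32}.
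\end{equation}

\begin{proposition}\label{Conc}
If $p\ge\max(4,\ln N)$, then $\|\Phi_N\|_{L^p(P)}\le p^C$.
\end{proposition}

\begin{proof}
Let $M=\max_{n\le N}\|\Phi_n\|_p$, which is finite. By (\ref{Knorms}), $K_t*K_s$ has Lipschitz constant $O(t^{-3/2})$ when $t/2\le s\le2t$. So (\ref{semi}) gives, for $2\le n\le N$,
\[
|k_n(x,y)-k_n(x,y')|\le C\big(M+\Phi_n\circ\theta_x+|y-y'|\big)n^{-\frac32}.
\]
By Proposition \ref{Reg},
\[
\sup_lG^{[x]}_n(l)\le Cp^2(M+\Phi_n\circ\theta_x)^{1-\beta}n^{-\frac32}.
\]
Fix a large $n\le N$ and $y\in\bbZ^2$, and consider $\Gamma$ and $A_v$ from Proposition \ref{Sens}, with $x=0$. The supremum in $\Gamma$ involves $O(N)$ pairs $(j,t)$, and $N^{1/p}\le e$. Therefore
\begin{equation}\label{Gam}
\|\Gamma\|_{p/(1-\beta)}\le Cp^2M^{1-\beta}.
\end{equation}

The variable $k_n(0,y)$ depends on finitely many $\om_v$. Reveal them one at a time, and let $\bbE_{v-}$ and $\bbE_v$ be the conditional expectations just before and just after $\om_v$ is revealed. If $\om'$ is obtained by resampling $\om_v$, then $\bbE_vf(\om')=\bbE_{v-}f(\om)$ for every $f\ge0$. By Proposition \ref{Sens} and the conditional Cauchy--Schwarz inequality, the martingale differences $d_v=(\bbE_v-\bbE_{v-})k_n(0,y)$ satisfy
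\[
d_v^2\le p^Cn^{-3}\,(\bbE_v\Gamma^2+\bbE_{v-}\Gamma^2)\,(\bbE_vA_v^2+\bbE_{v-}A_v^2).
\]
We use three martingale inequalities (see \cite{Bur}). The first is Burkholder's inequality $\|\sum d_v\|_p\le Cp\|(\sum d_v^2)^{1/2}\|_p$. The second is Doob's maximal inequality. The third is its dual form $\|\sum_v\bbE_vY_v\|_s\le s\|\sum_vY_v\|_s$, valid for $Y_v\ge0$ and $s\geq1$, and also with $\bbE_{v-}$. Together with H\"older's inequality they give
\[
n^{\frac32}\|k_n(0,y)-K_n(y)\|_p\le p^C\,\|\Gamma\|_{p/(1-\beta)}\,\Big\|\sum_vA_v^2\Big\|_{p/(2\beta)}^{\frac12}\le p^CM^{1-\beta},
\]
where the last step uses (\ref{Gam}). Only $O(N^2)$ points $y$ contribute to $\Phi_n$, and $\Phi_n\le C$ for bounded $n$. Hence $M\le p^CM^{1-\beta}$, that is, $M\le p^{C/\beta}$.
\end{proof}

\subsection{The averaged kernel}

\begin{proposition}\label{Ann}
There is a positive definite matrix $\Sigma$ such that
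\[
\|\varrho K_n-g_{n\Sigma}\|_{\ell^\infty(\bbZ^2)}=\tO(n^{-\frac32}).
\]
\end{proposition}

\begin{proof}
By the Gaussian bound in Proposition \ref{Decay}, the region $|y|>\sqrt n\ln n$ contributes less than any power of $n$ to all the sums below. In the identity $\sum_l\mu_lk_n([0],l)=1$, group the scatterers by unit squares and replace $k_n$ by $K_n$, as in the proof of (\ref{semi}). By Proposition \ref{Conc} we get $\varrho\|K_n\|_1=1+\tO(n^{-1/2})$. For large $n$ let $q_n=K_n/\|K_n\|_1$, and for the remaining $n$ let $q_n=\one_{\{0\}}$. These are symmetric probability distributions with finite support, and $q_n-\varrho K_n=\tO(n^{-3/2})$ by (\ref{sup}). By (\ref{semi}), for $t/2\le s\le2t$,
\begin{equation}\label{qsemi}
\begin{split}
\|q_{t+s}-q_t*q_s\|_\infty&=\tO(t^{-\frac32}),\\
\sum_y|y|^k\,|q_{t+s}-q_t*q_s|(y)&=\tO(t^{\frac{k-1}2})\qquad(k=2,4).
\end{split}
\end{equation}

Let $\Sigma_n$ be the covariance of $q_n$. Then $\Sigma_{t+s}=\Sigma_t+\Sigma_s+\tO(t^{1/2})$. So the limit $\Sigma^*_n=\lim_k2^{-k}\Sigma_{2^kn}$ exists, $\Sigma_n^*-\Sigma_n=\tO(n^{1/2})$, and $\Sigma^*_{t+s}=\Sigma^*_t+\Sigma^*_s$ for $t/2\le s\le2t$. By induction $\Sigma_n^*=n\Sigma$, where $\Sigma=\Sigma_1^*$.

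Let $\hat q_n$ be the characteristic function of $q_n$, and put
\[
\zeta_n(\xi)=e^{-\frac12\langle\Sigma_n\xi,\xi\rangle},\qquad D_n=\sup_{\xi\neq0}|\xi|^{-4}|\hat q_n(\xi)-\zeta_n(\xi)|<\infty.
\]
Take $t=\lfloor n/2\rfloor$ and $s=n-t$. Both $\hat q_n-\hat q_t\hat q_s$ and $\zeta_n-\zeta_t\zeta_s$ are equal to
\[
-\tfrac12\langle(\Sigma_n-\Sigma_t-\Sigma_s)\xi,\xi\rangle+\tO(n^{\frac32})|\xi|^4.
\]
For the first this follows from symmetry and (\ref{qsemi}). For the second it follows from $|(e^{-x}+x)-(e^{-x'}+x')|\le|x-x'|\max(x,x')$ for $x,x'\geq0$. Hence $D_n\le D_t+D_s+\tO(n^{3/2})$, which implies $D_n=\tO(n^{3/2})$. Thus
\begin{equation}\label{four}
|\hat q_n(\xi)-e^{-\frac n2\langle\Sigma\xi,\xi\rangle}|=\tO(n^{-\frac12})(1+\sqrt n|\xi|)^4.
\end{equation}
In particular $q_n$, rescaled by $\sqrt n$, converges weakly to the centered Gaussian law with covariance $\Sigma$. Since $q_n\le C/n$, the limit has a bounded density, and so $\Sigma$ is positive definite.

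By (\ref{Knorms}) we have $\|\nabla q_n\|_1=\tO(n^{-1/2})$. Hence $|\hat q_n(\xi)|=\tO(1)(1+\sqrt n|\xi|)^{-1}$ on $[-\pi,\pi]^2$. Halving $n$ three times and using (\ref{qsemi}), we write $q_n=q_{n_1}*\dots*q_{n_8}+\tO(n^{-3/2})$, where $\sum n_k=n$ and $|n_k-n/8|\le1$. Replace the eight characteristic functions by Gaussians one at a time, using (\ref{four}) for one factor and the decay of the other seven. On $[-\pi,\pi]^2$ this gives
\[
\Big|\prod_{k=1}^8\hat q_{n_k}(\xi)-e^{-\frac n2\langle\Sigma\xi,\xi\rangle}\Big|=\tO(n^{-\frac12})(1+\sqrt n|\xi|)^{-3}.
\]
The integral of the right hand side is $\tO(n^{-3/2})$, and Fourier inversion completes the proof.
\end{proof}

\subsection{Completion of the proof}
Apply Proposition \ref{Conc} with $p=(\ln n)^2$, Markov's inequality and Proposition \ref{Ann}. Outside an event of probability at most $Cn^3e^{-(\ln n)^2}$,
\begin{equation}\label{good}
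k_t(x,y)=\varrho^{-1}g_{t\Sigma}(y-x)+\tO(n^{-\frac32})
\end{equation}
for all $n/4\le t\le n$, $|x|\le10R_0n$ and $y\in\bbZ^2$. The last $n$ for which this fails has finite moments of all orders. Assume (\ref{good}), with $n$ large. By Proposition \ref{Reg},
\begin{equation}\label{grad}
\sup_lG^{[x]}_t(l)=\tO(n^{-\frac32})
\end{equation}
for the same $t$ and $x$.

Let $F$ be an elementary function supported on $\cM_l$, where $|z_l|\le3R_0n$, and let $n/2\le t\le n$. Apply Lemma \ref{Dual} with $N=n$, $Q'=Q$, $b=F$ and $a=\one_{\cM_{[x]}}\circ T^{-t}-\bar u_t^{[x]}(l)$. By (\ref{grad}),
\[
\mu_{[x]}\,\bar u^F_t([x])=\int F\cdot\one_{\cM_{[x]}}\circ T^{-t}\,d\mu=\mu(F)\,\bar u_t^{[x]}(l)+\tO(n^{-\frac32}).
\]
By (\ref{grad}) we may replace $l$ on the right by a neighboring scatterer $[y]$. Then (\ref{good}) gives
\[
\bar u_t^F([x])=\varrho^{-1}\mu(F)\,g_{t\Sigma}(z_l-x)+\tO(n^{-\frac32}).
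\]
This holds for all $x\in\bbZ^2$, since for $|x|>10R_0n$ the left hand side vanishes and the Gaussian is negligible. Proposition \ref{Reg} now gives $\sup_{l'}G_t^F(l')=\tO(n^{-3/2})$.

Let $\|h\|_{\rm Lip},\|f\|_{\rm Lip}\le1$, $L=\lceil(\ln n)^2\rceil$ and $t=n-L$. For a bounded function $b$ on $\cM_i$ we have $\int hb\,d\mu=\int h\cdot(b*\eta)\,d\mu+O(\ve)$. So Lemma \ref{Dual}(i) and the last two estimates yield
\begin{equation}\label{hF}
\int h\cdot F\circ T^t\,d\mu=\varrho^{-1}\mu(h)\mu(F)\,g_{t\Sigma}(z_l-z_i)+\tO(n^{-\frac32}).
\end{equation}
If $|i-j|>R_0n$ the assertion of the theorem is trivial, so assume the opposite. Define $F^*$ on each stable manifold as the value of $f\circ T^L$ at its midpoint. Then $|F^*-f\circ T^L|\le C\Lambda^{-L}$ almost everywhere. The function $F^*$ is a sum of $O(L^2)$ elementary functions, supported on scatterers $l$ with $|l-j|\le R_0L$. For these,
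\[
g_{t\Sigma}(z_l-z_i)=g_{n\Sigma}(z_j-z_i)+\tO(n^{-\frac32}).
\]
Summing (\ref{hF}) over $l$ proves Theorem \ref{LLT}. \qed

\section{Berry--Esseen bounds and asymptotic moments: Proof of Theorem \ref{BE}}\label{sec7}

Let $\chi$ be either the indicator of one of the sets $A$, or a monomial of degree $k$ on $\bbR^2$. In the first case put $k=0$. By Proposition \ref{Decay} we may disregard the scatterers with $|z_j|>\sqrt n\ln n$. There are $O(n(\ln n)^2)$ others. Apply Theorem \ref{LLT} to each of them with $f=\one_{\cM_j}$, and group them by unit squares. For large $n$ this gives
\[
\int\chi(n^{-\frac12}S_n)\,d\nu=\sum_{|y|\le\sqrt n\ln n}\frac{\pi(y)}\varrho\,\chi(n^{-\frac12}y)\,g_{n\Sigma}(y)+O\big(n^{-\frac12}(\ln n)^{C+k}\big).
\]
For indicators we used here that a neighborhood of bounded width of the boundary of $\sqrt nA$ has Gaussian mass $O(n^{-1/2})$. If $\pi(y)$ is replaced by $\varrho$, the sum becomes a Riemann sum, equal to $\int\chi g_\Sigma+O(n^{-1/2})$.

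It remains to bound $\sum_y(\pi(y)-\varrho)\chi(n^{-1/2}y)g_{n\Sigma}(y)$. The variables $\pi(y)$ are bounded, and $\bbZ^2$ splits into finitely many classes on each of which they are independent. The squares of the coefficients add up to at most $C_k/n$. By Hoeffding's inequality, the absolute value of the sum exceeds $n^{-1/2}\ln n$ with probability at most $Ce^{-c_k(\ln n)^2}$. Half-planes and products of intervals cut only polynomially many different subsets out of $\{y\in\bbZ^2:|y|\le\sqrt n\ln n\}$, and there are finitely many monomials of each degree. The Borel--Cantelli lemma completes the proof of both parts. \qed

\section{Examples}\label{sec8}

\subsection{Random shapes and impurities}
Place a disk of radius $0.4$ at each point of $\bbZ^2$. Since $0.4>\sqrt2/4$, only the horizontal and vertical corridors, of width $0.2$, remain open. In each cell $v+[0,1)^2$ put one more scatterer, which contains the disk of radius $0.11$ about the center of the cell and is contained in the concentric disk of radius $0.3$. These scatterers close the corridors and keep a positive distance from the large disks. Choose them independently, from any distribution on shapes with uniform bounds on the curvature, its reciprocal and its derivative. Then Assumption \ref{Ass} holds. For instance, one may take disks with random radii and centers. One may also take two fixed shapes with probabilities $p$ and $1-p$, which describes a crystal with an arbitrary concentration of impurities.

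\subsection{Frozen displacements}
Start with a $\bbZ^2$-periodic table in which every segment of some fixed length meets the interior of a scatterer. By compactness this property, and the separation of the scatterers, persist if each scatterer is moved by less than some $\ve_0>0$. Move the scatterers by independent identically distributed vectors of length less than $\ve_0$. More generally, the displacements may be any equivariant function of finite range of an i.i.d. field, subject to the same bound. Assumption \ref{Ass} again holds, and Theorems \ref{LLT} and \ref{BE} apply.

\end{document}
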